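\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{Thm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}
\def\ZZ{\mathbb{Z}}\def\NN{\mathbb{N}}\def\QQ{\mathbb{Q}}\def\bA{\mathbb{A}}
\def\Gg{\mathfrak{g}}\def\UU{\mathbf{U}}\def\ff{\mathbf{f}}\def\BB{\mathbf{B}}
\def\bN{\mathbf{N}}\def\bL{\mathbf{L}}\def\bn{\mathbf{n}}
\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}\def\cG{\mathcal{G}}\def\cR{\mathcal{R}}\def\cO{\mathcal{O}}
\def\eps{\varepsilon}\def\la{\lambda}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

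\title{Hall algebras and canonical bases\\ of shifted quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a canonical basis of the entire shifted quantum affine algebra, for every simply-laced Lie algebra and every shift. After one family of central variables is adjoined, its structure constants are positive for all shifts in types $A_n$, $D_4,\dots,D_7$, $E_6$, $E_7$, and for half of the shifts in the remaining types $D_n$. This includes the unshifted quantum loop algebra in every simply-laced type other than $E_8$. Positivity is deduced from the Hall algebra of an affine quiver of larger rank.
\end{abstract}

\tableofcontents

\section{Introduction}

Goyal and Samuelson \cite{GS} found a deformation of one shifted quantum affine algebra of $\mathfrak{sl}_2$ inside a Hall algebra, and they asked for a theory of canonical bases in the shifted setting. We give such a theory for the algebras of Finkelberg and Tsymbaliuk \cite{FT}, in all simply-laced types and for all shifts. The basis is characterized by bar invariance and a condition at $v=\infty$. We prove that its structure constants are positive,\footnote{Positivity holds after adjoining central variables, much as $\mathfrak{gl}_n$ is obtained from $\mathfrak{sl}_n$.} except in type $E_8$ and for half of the shifts in type $D_n$ with $n\geq 8$, where the question stays open.

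\subsection{Hall algebras and canonical bases}

By theorems of Ringel and Green \cite{Rin,Gre}, the positive half of a quantum group is the composition subalgebra of the Hall algebra of a quiver. Lusztig replaced functions by perverse sheaves and obtained the canonical basis. Both this basis and its dual have positive structure constants \cite{Lus}.

Less is known for an entire quantum group. Berenstein and Greenstein \cite{BG} glued the dual canonical bases of the two halves algebraically. In finite simply-laced type, Qin \cite{Qin} used quiver varieties to construct a positive basis of a central extension, and Shen \cite{Shen} obtained a positive basis from cluster theory. These two positivity theorems do not reach affine type.

\subsection{Shifted affine algebras}

The shifted quantum affine algebra attached to a coweight $\mu$ maps to infinitely many quantized $K$-theoretic Coulomb branches \cite{FT}. There is one for each choice of gauge ranks $\bN$ and framing ranks $\bL$ with
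\begin{equation}\label{eq:mu}
\mu=\sum_i L_i\varpi_i-\sum_i N_i\alpha_i .
\end{equation}
Cautis and Williams \cite{CW} gave each Coulomb branch a positive basis, using coherent sheaves. For unframed quivers this basis has been compared with Lusztig's dual canonical basis, by Finkelberg and Fujita \cite{FF} in type $A_1$, and by Cautis and Vasserot \cite{CV} in type $ADE$ when $\sum N_i\alpha_i$ is strictly dominant.

These results concern one Coulomb branch at a time. The shifted algebra is only recovered when $\bN$ tends to infinity with $\mu$ fixed, and this forces the framing to grow as well. The problem is to find a single basis of the shifted algebra which is compatible with all large $\bN$ at once.

\subsection{Main results}

Let $\Gg$ be simple and simply-laced, with Dynkin diagram $I$. We work with a central extension $\UU_\mu$ of the shifted quantum affine algebra over a ring $\cR$ of symmetric functions, with one family of variables for each vertex (Definition~\ref{def:U}). For $J\subset I$, let $\UU_{\mu,J}$ be the quotient in which only the families indexed by $J$ survive. The shifted quantum affine algebra itself is $\UU_{\mu,\emptyset}$.

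For each solution of \eqref{eq:mu}, an element $x\in\UU_\mu$ acts by a difference operator, whose coefficients we expand in $t=v^{-1}$. We show that these expansions stabilize as $\bN\to\infty$. The limit $[x]$ is a Laurent series in $t^{1/2}$, and its coefficients are combinations of \emph{stable labels}. A stable label consists of a coweight of $\prod_i GL_{N_i}$ and an irreducible character of its centralizer, both padded with zeros as $\bN$ grows.

\begin{Thm}[see Theorem~\ref{thm:basis}]\label{thm:1}
Let $\Gg$ and $\mu$ be arbitrary. For each stable label $g$ there is a unique integral, bar-invariant element $b_g\in\UU_\mu$ with $[b_g]=g+O(t^{1/2})$. These elements form a basis of $\UU_\mu$ over $\QQ(v^{1/2})\otimes\cR$, with structure constants in $\cR[v^{\pm1/2}]$. In particular, they give a basis of every $\UU_{\mu,J}$.
\end{Thm}

The basis contains the real loop generators and the rational Schur functions in the Cartan generators. It also contains Lusztig's dual canonical basis of the subalgebra generated by the raising operators of nonnegative loop degree.

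\begin{Thm}[see Theorem~\ref{thm:pos}]\label{thm:2}
Suppose that attaching a new leaf to each vertex of a nonempty set $J\subset I$ gives a diagram of type $ADE$, and that $\mu$ is congruent modulo the root lattice to an integral combination of the $\varpi_j$ with $j\in J$. Then the products of the $b_g$ with the rational Schur functions in the central variables form a basis of $\UU_{\mu,J}$ with structure constants in $\NN[v^{\pm1/2}]$.
\end{Thm}

A single vertex $J$ with these properties exists in all the cases listed in the abstract. In type $A_{n-1}$ the theorem gives a positive basis of a $\mathfrak{gl}_n$ version of the shifted algebra, for every shift. It appears to be new even for $\mu=0$.

The link with the Hall algebra is a Plancherel formula (Proposition~\ref{prop:planch}), which expresses Lusztig's bilinear form through the coefficients of difference operators. It implies that every dual canonical basis element in the subalgebra above is sent to an element characterized as in Theorem~\ref{thm:1}, or to zero. We apply this to the larger diagram of Theorem~\ref{thm:2}, treating the framing as additional gauge vertices. This intermediate step (Corollary~\ref{cor:unframed}) is close to the main result of \cite{CV}. We use neither \cite{CV} nor \cite{CW}.

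Several of our tools have well-known sources. The difference operators come from \cite{GKLO,BFN,FT}, and we write them in the abelianized form of \cite{BDG}. The residue conditions go back to \cite{GKV}; for Coulomb branches see \cite{SS,Kly}. Our Plancherel measure is a truncation of the Schur index measure for line operators \cite{GKL}, and the proof is a contour shift in the style of \cite{HO}. Ostrik \cite{Ost} used orthogonality in a similar way on the nilpotent cone. The idea of building a canonical basis by stabilization in the rank is due to \cite{BLM}.

\subsection{Future directions}

We do not prove positivity in type $E_8$, or for the two spinor classes of shifts in type $D_n$ with $n\geq8$. We expect it to hold in all cases, even with $J=I$. Our method would give this if Theorem~\ref{thm:half} were known for arbitrary trees. We make no positivity claim for $J=\emptyset$, since killing the central variables sends some rational Schur functions to $-1$.

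We also do not treat the deformation by a central charge considered in \cite{GS}. Finally, it would be natural to compare the images of the $b_g$ with the basis of \cite{CW} for framed quivers.

\subsection{Structure and notation}

Section~\ref{sec:back} defines the algebras and recalls what we need about the dual canonical basis. Section~\ref{sec:diff} introduces the difference operators. Section~\ref{sec:hall} proves the Plancherel formula and treats the positive half. Theorem~\ref{thm:1} is proved in Section~\ref{sec:basis}, and Theorem~\ref{thm:2} in Section~\ref{sec:pos}. The main notation is as follows.
\begin{enumerate}[nosep]
\item $t=v^{-1}$, \ $\bA=\ZZ[t^{\pm1/2}]$, \ $\Bbbk=\QQ(t^{1/2})$.
\item $\UU_\mu$ is the extended shifted algebra, $\cG$ its Cartan part, and $\cR$ its ring of central variables.
\item $\ff$ is the composition algebra of the affine quiver, and $\BB$ its dual canonical basis.
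\item $\cC$ is an algebra of difference operators, and $\pi:\UU_\mu\to\cC$ the action.
\end{enumerate}

\section{Background}\label{sec:back}

\subsection{Shifted quantum affine algebras}

Let $(a_{ij})$ be the Cartan matrix of $\Gg$, and write $i\sim j$ if $a_{ij}=-1$. We identify coweights with weights and fix $\mu=\sum_i\mu_i\varpi_i$.

Let $\Lambda=\ZZ[S^{\pm1},e_m^+,e_m^-: m\geq1]$. We evaluate $\Lambda$ at variables $w_1,\dots,w_n$ by sending $S$ to $(w_1\cdots w_n)^{1/2}$, and $e^\pm_m$ to the elementary symmetric functions of the $w_a^{\pm1}$. Let $p_m$, for $m\neq0$, be the power sums, and put $A^\pm(u)=\sum_{m\ge0} e_m^\pm u^{\mp m}$.

By \cite{Koi}, the ring $\ZZ[e^\pm_m]$ has a basis of \emph{rational Schur functions} $s_{\nu,\nu'}$, indexed by pairs of partitions. For large $n$, the element $s_{\nu,\nu'}$ evaluates to the irreducible character of $GL_n$ with highest weight $(\nu_1,\nu_2,\dots,0,\dots,0,\dots,-\nu_2',-\nu_1')$. We call $\{S^ms_{\nu,\nu'}\}$ the \emph{Schur basis} of $\Lambda$, and use the same name for tensor products. Any finite part of it evaluates to distinct irreducible characters when $n$ is large.

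Let $\cG$ and $\cR$ be two copies of $\Lambda^{\otimes I}$. We write $S_i,p_{i,m},A_i^\pm$ for the above elements in $\cG$, and $Z_i,P_i^\pm$ for the copies of $S_i,A_i^\pm$ in $\cR$. Put $K_i=S_i^2Z_i^{-1}\prod_{j\sim i}S_j^{-1}$ and
\begin{equation}\label{eq:psi}
\sum_m\psi^\pm_{i,m}u^{-m}=(u^{\mu_i/2}K_i)^{\pm1}\,\frac{P_i^\pm(u)\prod_{j\sim i}A_j^\pm(u)}{A_i^\pm(-vu)\,A_i^\pm(-v^{-1}u)} .
\end{equation}

\begin{dfn}\label{def:U}
The $\Bbbk\otimes\cR$-algebra $\UU_\mu$ is generated by the commutative ring $\cG$ and by elements $E_{i,k}$ and $F_{i,l}$, where $k\in\ZZ$ and $l\in\mu_i/2+\ZZ$. With $E_i(z)=\sum_kE_{i,k}z^{-k}$, the relations are
\begin{gather}
S_iE_{j,k}=v^{\delta_{ij}}E_{j,k}S_i,\qquad [p_{i,m},E_{j,k}]=\delta_{ij}(v^m-v^{-m})E_{j,k+m},\label{r1}\\
\begin{aligned}
(z-v^2z')E_i(z)E_i(z')&=(v^2z-z')E_i(z')E_i(z),\\
(vz+z')E_i(z)E_j(z')&=(z+vz')E_j(z')E_i(z)&&(i\sim j),\\
E_i(z)E_j(z')&=E_j(z')E_i(z)&&(a_{ij}=0),
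\end{aligned}\label{r2}\\
\Sym_{k,k'}\big(E_{i,k}E_{i,k'}E_{j,l}-(v+v^{-1})E_{i,k}E_{j,l}E_{i,k'}+E_{j,l}E_{i,k}E_{i,k'}\big)=0\quad(i\sim j),\label{r3}
\end{gather}
the same relations for the $F_{i,l}$ with $v$ replaced by $v^{-1}$, and
\begin{equation}\label{r4}
[E_{i,k},F_{j,l}]=\delta_{ij}(v-v^{-1})(\psi^-_{i,k+l}-\psi^+_{i,k+l}).
\end{equation}
The \emph{bar involution} is the anti-automorphism that inverts $v^{1/2}$ and fixes $\cR$, $\cG$ and all $E_{i,k},F_{i,l}$. For $J\subset I$, setting $P_i^\pm=1$ and $Z_i=1$ for $i\notin J$ defines quotients $\cR_J$ and $\UU_{\mu,J}$.
\end{dfn}

\begin{rem}
Choose signs $o(i)$ with $o(i)=-o(j)$ for $i\sim j$. The usual Drinfeld generators $x^+_{i,k}$ are proportional to $o(i)^kE_{i,k}$, and likewise for the $F$'s. The usual Heisenberg generators are obtained from the $p_{i,m}$ by the invertible quantum Cartan matrix. After this change of variables, $\UU_{\mu,\emptyset}\otimes\mathbb C(v^{1/2})$ is the algebra of \cite{GS} with total shift $\mu$ and central charge $1$. Up to invertible central elements, this is the adjoint algebra of \cite{FT}.
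\end{rem}

Let $U^>$ be the $\Bbbk$-algebra with generators $E_{i,k}$ and relations \eqref{r2} and \eqref{r3}. It is isomorphic to the subalgebra of $U_v(\widehat\Gg)$ generated by the $x_{i,k}^+$; see \cite{Beck} and \cite[Proposition 5.1]{FT}.

\subsection{The dual canonical basis}

Let $\ff$ be the positive part of $U_v(\widehat\Gg)$ over $\Bbbk$, that is, the generic composition algebra of an affine quiver. It has a twisted coproduct $r$ and a symmetric form with $(xx',y)=(x\otimes x',r(y))$ \cite[Chapter 1]{Lus}. Let $\BB$ be the basis dual to the canonical basis, with its elements of weight $\beta$ multiplied by $v^{(\beta,\beta)/4}$.

\begin{thm}[{\cite[Chapter 14]{Lus}; see \cite[Section 2]{FF} for the normalization}]\label{thm:lus}
The structure constants of $\BB$ lie in $\NN[t^{\pm1/2}]$. An anti-automorphism inverting $t^{1/2}$ fixes every element of $\BB$. For $b,b'\in\BB$ of weight $\beta$ we have $t^{(\beta,\beta)/2}(b,b')\in\delta_{b,b'}+t\ZZ[[t]]$.
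\end{thm}

Let $\Phi$ be the set of affine roots $\alpha+k\delta$, where $\alpha$ is a positive root of $\Gg$ and $k\geq0$. An infinite reduced word gives a convex order on $\Phi$ and root vectors $e_\beta$ for $\beta\in\Phi$, with $e_{\alpha_i+k\delta}=o(i)^kx_{i,k}^+$ \cite[Section 1]{BCP}. Let $\ff_>$ be the subalgebra they generate. Put $E_\beta=v^{-1/2}(v-v^{-1})e_\beta$, and identify $E_{\alpha_i+k\delta}$ with $E_{i,k}$. We use three known facts.

\begin{enumerate}[label=(F\arabic*)]
\item The set $\BB_>=\BB\cap\ff_>$ is a basis of $\ff_>$, and it contains the $E_\beta$. The ordered monomials in the $E_\beta$, normalized by powers of $t^{1/2}$, form a basis of $\bA\BB_>$. The elements of $\BB_>$ are the bar-invariant elements congruent to one of these monomials modulo the $t\ZZ[t]$-span of the monomials \cite[Theorems 4.25 and 4.29]{Kim}.
\item If $\beta'<\beta''$, then $E_{\beta''}E_{\beta'}-v^{(\beta',\beta'')}E_{\beta'}E_{\beta''}$ is a combination of monomials in the root vectors lying strictly between them \cite{Beck}.
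\item We have $(E_\beta,E_\beta)=v-v^{-1}$. There is a graded subalgebra $\ff'$, containing the imaginary root vectors, such that $\ff=\ff_>\otimes\ff'$ and $(xy,x'y')=(x,x')(y,y')$ for $x,x'\in\ff_>$ and $y,y'\in\ff'$ \cite[Section 1]{BCP}, \cite[Chapters 38 and 40]{Lus}. Hence $\ff_>^\perp$ is a left ideal, so $r(\ff_>)\subset\ff\otimes\ff_>$.
\end{enumerate}

The next lemma is a case of \cite[Section 6]{Kle}.

\begin{lem}\label{lem:root}
If $\beta=\alpha+k\delta\in\Phi$ and $\alpha$ is not simple, then there are $\beta',\beta''\in\Phi$ with sum $\beta$ such that
\[(t-t^{-1})E_\beta=t^{1/2}E_{\beta'}E_{\beta''}-t^{-1/2}E_{\beta''}E_{\beta'}.\]
In particular, $\ff_>$ is the subalgebra of $U^>$ generated by the $E_{i,k}$ with $k\geq0$.
\end{lem}
\begin{proof}
Choose $\beta'<\beta''$ with sum $\beta$ so that the interval between them is minimal. Suppose $\beta$ is a sum of two or more roots strictly inside this interval. One summand $\eta$ has $(\eta,\beta)=1$, so $\beta-\eta$ is a root, and it lies inside the interval by convexity. This contradicts minimality.

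By (F1), (F2) and positivity, we therefore have $t^{1/2}E_{\beta'}E_{\beta''}=b+cE_\beta$ with $b\in\BB_>$ and $c\in t\NN[t]$. The right side of the claimed identity is then $(c-\bar c)E_\beta$. At $t=1$ we have $[e_{\beta'},e_{\beta''}]=\pm e_\beta$. This gives $c'(1)=1$, so $c=t$.
\end{proof}

Put $\rho_{ii}(\xi)=(1-t^2\xi)/(t^2-\xi)$. Put $\rho_{ij}(\xi)=(t+\xi)/(1+t\xi)$ if $i\sim j$, and $\rho_{ij}=1$ otherwise. The following formula says that Lusztig's form agrees on $\ff_>$ with the shuffle pairing (compare \cite{NT}).

\begin{lem}\label{lem:pair}
For $k_s,l_s\geq0$ we have
\begin{equation}\label{eq:pair}
(E_{i_1,k_1}\cdots E_{i_n,k_n},E_{j_1,l_1}\cdots E_{j_n,l_n})=(v-v^{-1})^n\CT\sum_\sigma\prod_su_s^{l_{\sigma(s)}-k_s}\!\!\prod_{\substack{s<s'\\ \sigma(s)>\sigma(s')}}\!\!\rho_{i_si_{s'}}(u_s/u_{s'}).
\end{equation}
Here $\sigma$ runs over the permutations with $j_{\sigma(s)}=i_s$, each $\rho$ is expanded at $0$, and $\CT$ is the constant term.
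\end{lem}
\begin{proof}
Let $\beta=\alpha_i+k\delta$ and $y\in\ff_>$. By (F3), the part of $r(y)$ whose second factor has weight $\beta$ has the form $r_{i,k}(y)\otimes E_{i,k}$. Since $\beta$ is not a sum of two or more elements of $\Phi$, we get
\[(xE_{i,k},y)=(v-v^{-1})(x,r_{i,k}y),\qquad r_{i,k}(yy')=y\,r_{i,k}(y')+v^{(\alpha_i,|y'|)}r_{i,k}(y)y',\]
where $|y'|$ is the weight of $y'$.

The Drinfeld generator $x^-_{i,-k}$ lies in the negative part of $U_v(\widehat\Gg)$. By repeated use of \cite[3.1.6]{Lus}, the component of $[y,x^-_{i,-k}]$ in $\ff K_\beta$ is $r_{i,k}(y)K_\beta$ times a scalar independent of $y$. Drinfeld's relations now give $r_{i,k}(E_{j,l})=\delta_{ij}\Theta_{i,l-k}$. Here $\Theta_i(u)=1+\sum_{s>0}\Theta_{i,s}u^{-s}$ is the Cartan current, normalized to have coefficients in $\ff'$. It satisfies
\[v^{a_{ij}}\Theta_i(u)E_j(z)=\rho_{ij}(z/u)E_j(z)\Theta_i(u).\]
Move $\Theta_i$ to the right end of the word. There only its constant term pairs with $\ff_>$, by (F3). Induction on $n$ gives \eqref{eq:pair}.
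\end{proof}

\section{Difference operators}\label{sec:diff}

\subsection{The algebra $\cC$}

Fix $\bN,\bL\in\NN^I$ satisfying \eqref{eq:mu}. For each $i$, take $N_i$ \emph{gauge} variables of color $i$ and $L_i$ \emph{flavor} variables attached to $i$. All of these are denoted $w_a$. We evaluate $\cG$ at the gauge variables and $\cR$ at the flavor variables. Let $W$ be the product of the symmetric groups permuting each of these sets.

Write $a\approx b$ for distinct gauge variables of the same color. Write $a\sim b$ for gauge variables of adjacent colors, or for a gauge variable and a flavor variable attached to its color. Put
\[\gamma_{ab}(\xi)=\begin{cases}(\xi+\xi^{-1}-t-t^{-1})^{-1}&a\approx b,\\ \xi^{1/2}+\xi^{-1/2}&a\sim b,\\ 1&\text{otherwise.}\end{cases}\]
For gauge variables of colors $i,j$ we have $\gamma_{ab}(t/\xi)/\gamma_{ab}(t\xi)=\rho_{ij}(\xi)$. For $a\approx b$ we have $\gamma_{ab}(t\xi)=t\xi/((1-\xi)(1-t^2\xi))$.

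A \emph{weight} is an integer vector $\la=(\la_a)$ that vanishes on the flavor variables. A gauge variable is \emph{active} if $\la_a\neq0$, and \emph{passive} otherwise. Let $\eps_a$ be the unit vectors, and put $h(\la)_a=\frac12\sum_{b\sim a}\min(\la_a,\la_b)$. We compare $W$-orbits of weights by the dominance order in each color.

Let $\cD$ be the space of finite formal sums $x=\sum_\la x_\la X^\la$ with
\begin{equation}\label{eq:parity}
x_\la\in w^{h(\la)}\,\Bbbk[w^{\pm1},S_i^{\pm1},Z_i^{\pm1}]\big[(w_a-t^nw_b)^{-1}:a\approx b,\ n\in\ZZ\big].
\end{equation}
We call $x$ \emph{integral} if $\Bbbk$ can be replaced here by $\bA$. The product is
\begin{equation}\label{eq:prod}
(fX^\la)(f'X^\kappa)=f(t^{-\kappa}w)f'(t^\la w)\,c(\la,\kappa)X^{\la+\kappa},\qquad
c(\la,\kappa)=\prod_{a,b}\prod_{j=0}^{\min(m,n)-1}\gamma_{ab}(t^{|m-n|+1+2j}w_a/w_b).
\end{equation}
The outer product is over ordered pairs for which $m=\la_a-\la_b$ and $n=\kappa_b-\kappa_a$ are both positive. Inverting $t^{1/2}$, or inverting all the $w_a$, turns $c(\la,\kappa)$ into $c(\kappa,\la)$. In particular, inverting $t^{1/2}$ in the coefficients defines a bar anti-involution of $\cD$.

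To realize $\cD$ by operators, orient the Dynkin diagram, and orient gauge--flavor pairs towards the flavor variable. Put
\[\phi_\la=\prod_{\substack{\{a\approx b\}\\ m=\la_a-\la_b\geq0}}\!\!(-t)^{\la_b}\prod_{j=0}^{m-1}\frac1{1-t^{2j-m}w_a/w_b}\ \cdot\!\!\prod_{\substack{a\to b\\ m=\la_b-\la_a}}\!\!w_b^{\la_b/2}\prod_{j=0}^{m-1}\gamma_{ab}(t^{m-1-2j}w_a/w_b).\]
Checking one pair $\{a,b\}$ at a time gives $\phi_\la(t^{-\kappa}w)\phi_\kappa(t^\la w)=c(\la,\kappa)\phi_{\la+\kappa}(w)$. So $\cD$ is associative, and it acts faithfully by
\[x\mapsto\sum_\la\tilde x_\la D^\la,\qquad \tilde x_\la(w)=(x_\la\phi_\la)(t^\la w),\qquad (D^\la f)(w)=f(t^{2\la}w).\]
The factor $w^{h(\la)}$ in \eqref{eq:parity} ensures that square roots enter $\tilde x_\la$ only through the $S_i$ and $Z_i$.

\begin{dfn}
Let $\cC=\cC_{\bN,\bL}$ be the algebra of $W$-invariant elements of $\cD$ that preserve the ring $\cO=\Bbbk[w^{\pm1},S_i^{\pm1},Z_i^{\pm1}]^W$.
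\end{dfn}

This is a residue model of the $K$-theoretic Coulomb branch (compare \cite{SS,Kly}), but we will not need that identification.

\begin{lem}\label{lem:poles}
Let $x\in\cC$, $a\approx b$ and $m=\la_a-\la_b$. For $n\equiv m \pmod 2$, let $\la'$ be obtained from $\la$ by changing $\la_a,\la_b$ to the integers with the same sum and with $\la'_a-\la'_b=n$.
\begin{enumerate}[label=(\alph*),nosep]
\item A pole of $x_\la$ along $w_b=t^nw_a$ is simple. It can occur only if $n\equiv m\pmod 2$, $|n|\geq|m|+2$ and $x_{\la'}\neq0$.
\item The function $\tilde x_\la+\tilde x_{\la'}$ has no pole along $w_b=t^{m+n}w_a$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $H$ be a component of the divisor $w_b=t^{m+n}w_a$. For $\kappa\neq\la$, the functions $f(t^{2\kappa}w)$ and $f(t^{2\la}w)$ agree on $H$ for all $f\in\cO$ exactly when $n\equiv m \pmod 2$ and $\kappa=\la'$.

Consider the operators that send $\cO$ to functions without a pole along $H$. This class is stable under $y\mapsto yf-f(t^{2\kappa}w)y$ for $f\in\cO$, an operation which kills the term $D^\kappa$. Starting from $x$ and using suitable $f$, we can kill every term other than $D^\la$ and $D^{\la'}$. These two are multiplied by units that agree on $H$.

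If $n\not\equiv m\pmod 2$ or $\la'=\la$, a single term remains, so $\tilde x_\la$ has no pole. Otherwise, apply the operation once more with $\kappa=\la'$ and with $f$ the first power sum. This multiplies $\tilde x_\la$ by an equation of $H$, so its pole is at most simple. Applying the two-term operator to $1$ then gives (b).

For (a), assume $m\geq0$. The function $\phi_\la$ has simple poles for $n=-m,-m+2,\dots,m-2$, so $x_\la$ has none there. The case $n=m$ is the case $\la'=\la$. For all other $n$, the function $\phi_\la$ is a unit along the divisor, and the claim follows from (b).
\end{proof}

By (a), each $x_\la$ has an expansion in $\QQ[w^{\pm1/2}]((t^{1/2}))$. Also, if $\la$ is a maximal weight of $x$, then $x_\la$ is a Laurent polynomial in the $w_a^{1/2}$. If $x$ is integral, Gauss's lemma shows that these expansions have integer coefficients and that this Laurent polynomial has coefficients in $\bA$.

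\subsection{Canonical elements}

The \emph{blocks} of a weight $\la$ are the orbits of its stabilizer in $W$ on the variables. A \emph{label} is a pair $(\la,\chi)$ in which $\la$ is dominant and $\chi$ satisfies \eqref{eq:parity}. Here $\chi$ is required to be a product, over the blocks, of irreducible characters of general linear groups and half-integral powers of determinants.

\begin{dfn}
An element $x\in\cC$ is \emph{canonical with label $(\la,\chi)$} if it is integral and bar-invariant, $x_\la=\chi+O(t^{1/2})$, and $x_\kappa=O(t^{1/2})$ for all other dominant $\kappa$.
\end{dfn}

\begin{lem}\label{lem:unique}
An integral bar-invariant element of $\cC$ whose coefficients are all $O(t^{1/2})$ is zero. There is at most one canonical element with label $(\la,\chi)$. It has $x_\la=\chi$, and its other dominant weights are lower than $\la$.
\end{lem}
\begin{proof}
In each case, the coefficient of a maximal weight is a bar-invariant Laurent polynomial over $\bA$ without negative powers of $t$. It therefore equals its value at $t=0$.
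\end{proof}

\begin{prop}[{compare \cite[Section 7]{FT}}]\label{prop:hom}
Evaluation of $\cG$ and $\cR$, together with
\[E_{i,k}\mapsto\sum_aw_a^kX^{\eps_a},\qquad F_{i,l}\mapsto\sum_aw_a^lX^{-\eps_a},\]
where $a$ runs over the gauge variables of color $i$, defines a homomorphism $\pi:\UU_\mu\to\cC$. It commutes with the bar involutions.
\end{prop}
\begin{proof}
These operators preserve $\cO$, because their simple poles along $w_a=w_b$ cancel on symmetric functions. Relations \eqref{r1} and \eqref{r2} follow directly from \eqref{eq:prod}.

The left side of \eqref{r3} has two dominant weights. The coefficient of $(1,1;1)$ is the symmetrization of an antisymmetric function, so it vanishes. The coefficient of $(2,0;1)$ involves only the active variables and does not depend on $\bN$. It vanishes by Lemma~\ref{lem:poles}(b), because $\phi_{(2,0;1)}$ has a pole along the relevant divisor. The relations among the $F$'s are checked in the same way.

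In $[E_{i,k},F_{j,l}]$ only the weight $0$ survives, and only for $i=j$. Let $\psi_i(u)=\prod_b\gamma(u/w_b)$ be the product over all variables, with $u$ treated as a further variable of color $i$. The commutator is $t-t^{-1}$ times the sum of the residues of $u^{k+l}\psi_i(u)\,du/u$ at the points $u=t^{\pm1}w_a$. The expansions of $\psi_i$ at $\infty$ and at $0$ are the two series \eqref{eq:psi}. This proves \eqref{r4}.
\end{proof}

\section{Hall algebra computations}\label{sec:hall}

Let $x\in U^>$ have degree $\bn\in\NN^I$, and put $\beta=\sum_in_i\alpha_i$. The weights of $\pi(x)$ are nonnegative. Each coefficient involves only the active variables and does not depend on $\bN$ or $\bL$. We may therefore speak of coefficients $x_\la$ indexed by multipartitions $\la$ of $\bn$. A \emph{positive label} is a label $(\la,\chi)$ in which $\la$ is a multipartition and $\chi\in w^{h(\la)}\ZZ[w^{\pm1}]$ involves only the active variables.

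\begin{thm}\label{thm:half}
For each positive label $g$ there is a unique $b_g^+\in U^>$ such that $\pi(b_g^+)$ is canonical with label $g$ for large $\bN$. These elements form a basis of $U^>$ which contains $\BB_>$. Its structure constants lie in $\NN[t^{\pm1/2}]$.
\end{thm}

We prove this in Section~\ref{sec:halfproof}, after computing Lusztig's form in terms of the $x_\la$.

\subsection{The Plancherel formula}

Define $\eta_m$ by $\eta_1=1$ and $\eta_{m+1}/\eta_m=t^{-2m}(1-t^{2m})(1-t^{2m+2})/(1-t^2)$. For a multipartition $\la$, let $W_\la$ be its stabilizer among the permutations of the active variables. Put
\[\Delta_\la=\prod_a\eta_{\la_a}\prod_{a\neq b}\ \prod_{j=0}^{\min(\la_a,\la_b)-1}\gamma_{ab}(t^{|\la_a-\la_b|+1+2j}w_a/w_b)^{-1},\]
where the products run over active variables and ordered pairs of them. Expanding in $t$ gives
\begin{equation}\label{eq:weyl}
\Delta_\la=t^{|\bn|-(\beta,\beta)/2}\Big(\prod_{a\approx b,\ \la_a=\la_b}(1-w_a/w_b)+O(t)\Big).
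\end{equation}
We write $\oint$ for the Haar integral over the compact torus, with $t$ a small positive number.

\begin{prop}\label{prop:planch}
For $x,y\in\ff_>$ of degree $\bn$ we have $(x,y)=(v-v^{-1})^{|\bn|}\{x,y\}$, where
\[\{x,y\}=\sum_\la\frac1{|W_\la|}\oint\Delta_\la(w)\,x_\la(w^{-1})\,y_\la(w).\]
\end{prop}
\begin{proof}
The form $\{x,y\}$ is defined on all of $U^>$. We compute it when $x$ and $y$ are words in the generators.

\textbf{Step 1: removing a letter.} Given $\la$, adjoin a new variable $u=w_0$ of color $i$. Then
\[c(\eps_0,\la)=\prod_b\gamma_{0b}(t^{\la_b}u/w_b),\qquad c(\la,\eps_0)=\prod_b\gamma_{0b}(t^{-\la_b}u/w_b),\]
where $b$ runs over the active variables of $\la$. Put $y_\la(u)=y_{\la+\eps_0}/c(\eps_0,\la)$.

Let $y=E_{j_1,l_1}\cdots E_{j_n,l_n}$. Moving the factor $X^{\eps_0}$ to the left shows that $y_\la(u)$ is the coefficient of $X^\la$ in
\[\sum_{s:\,j_s=i}u^{l_s}E^u_{j_1,l_1}\cdots E^u_{j_{s-1},l_{s-1}}E_{j_{s+1},l_{s+1}}\cdots E_{j_n,l_n},\qquad E^u_{j,l}=\sum_bw_b^l\rho_{ij}(u/w_b)X^{\eps_b}.\]
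Expand this at $u=0$. The coefficient of $u^k$ is a finite combination $\partial_{i,k}y$ of words, and $\partial_{i_n,k_n}\cdots\partial_{i_1,k_1}y$ is the constant term in \eqref{eq:pair}. It therefore suffices to prove that
\begin{equation}\label{eq:adj}
\{E_{i,k}x,y\}=\{x,\partial_{i,k}y\}.
\end{equation}

\textbf{Step 2: the left side.} The operator $E_{i,k}$ either creates a new active variable or raises an existing $\la_a$ by one. Hence
\[\{E_{i,k}x,y\}=\sum_\la\frac1{|W_\la|}\Big(J_0+\sum_aJ_a\Big),\]
where $a$ runs over the active variables of $\la$ of color $i$. Since $\Delta_{\la+\eps_0}=\Delta_\la/(c(\eps_0,\la)c(\la,\eps_0))$, the first term is
\[J_0=\oint\Delta_\la\,x_\la(w^{-1})\oint_{|u|=1}u^{-k}y_\la(u).\]
Writing $m=\la_a$ and $w'=t^{\eps_a}w$, the other terms are
\[J_a=\oint_{|w'|=1}(t^{m+1}w_a)^{-k}\,x_\la(w^{-1})\,\big(\Delta_{\la+\eps_a}\,c(\la,\eps_a)\,y_{\la+\eps_a}\big)(w').\]

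We may move the contour in $J_a$ to $|w|=1$. Indeed, by Lemma~\ref{lem:poles}(a), neither $x_\la$ nor $y_{\la+\eps_a}$ has a pole in between. The factor $c(\la,\eps_a)$ cancels against factors of $\Delta_{\la+\eps_a}$. The only poles of $\Delta_{\la+\eps_a}$ in the way come from $\gamma_{ab}(t^{-1}w'_a/w'_b)^{-1}$ with $a\sim b$ and $\la_b=m+1$, and these factors are among the cancelled ones.

\textbf{Step 3: residues.} All weights of $y$ are nonnegative. So Lemma~\ref{lem:poles}(a) shows that the only poles of $y_\la(u)$ with $0<|u|\leq1$ are the points $u=t^{m+1}w_a$, one for each $J_a$.

By Lemma~\ref{lem:poles}(b) for $E_{i,0}$, the operators $X^{\eps_0}$ and $X^{\eps_a}$ have opposite residues along $w_0=w_a$. Hence $X^\la X^{\eps_0}$ and $X^\la X^{\eps_a}$ have opposite nonzero residues along $w_0=t^{2m}w_a$, where $X^\la$ has neither a zero nor a pole. Comparing this with Lemma~\ref{lem:poles}(b) for $y$ gives
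\begin{equation}\label{eq:res}
\frac{y_{\la+\eps_0}}{c(\la,\eps_0)}\bigg|_{u=t^{m+1}w_a}=\frac{y_{\la+\eps_a}}{c(\la,\eps_a)}(w').
\end{equation}
We also have
\begin{equation}\label{eq:meas}
\frac{\big(\Delta_{\la+\eps_a}\,c(\la,\eps_a)^2\big)(w')}{\Delta_\la(w)}=-\Res_{u=t^{m+1}w_a}\frac{c(\la,\eps_0)}{c(\eps_0,\la)}\frac{du}u .
\end{equation}
To check this, note that each active $b\neq a$ contributes the factor
\[\gamma_{ab}(t^{m+1-\la_b}w_a/w_b)\big/\gamma_{ab}(t^{m+1+\la_b}w_a/w_b)\]
to both sides, while $a$ itself contributes $\eta_{m+1}/\eta_m$.

By \eqref{eq:res} and \eqref{eq:meas}, the term $J_a$ is minus the contribution of the pole $u=t^{m+1}w_a$ to $J_0$. So $J_0+\sum_aJ_a$ equals $J_0$ with the $u$-contour shrunk to a small circle around $0$. This is \eqref{eq:adj}.
\end{proof}

\subsection{The dual canonical basis in terms of difference operators}\label{sec:halfproof}

\begin{lem}\label{lem:int}
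For $b\in\BB_>$, the element $\pi(b)$ is integral.
\end{lem}
\begin{proof}
Let $x,y\in\pi(U^>)$ be integral, of degrees $\beta'$ and $\beta''$. We claim that $xy\equiv t^{(\beta',\beta'')}yx$ modulo $t^2-1$. We may invert the elements $1+t^nw_a/w_b$, which are not zero divisors modulo $t^2-1$. Then $x$ and $y$ are sums of products of the $X^{\eps_a}$ and of functions with integer exponents. Such functions are central modulo $t^2-1$, and the claim holds for the $X^{\eps_a}$ by \eqref{eq:prod}.

Lemma~\ref{lem:root} and induction on the height of $\alpha$ now show that every $\pi(E_{\alpha+k\delta})$ is integral. The lemma follows from (F1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Throughout, $\bN$ is large compared with the degrees involved.

\textbf{Step 1: the elements of $\BB_>$ are canonical up to sign.} The leading term in \eqref{eq:weyl} is the Weyl measure, for which the characters $\chi$ are orthonormal. Let $x\in\ff_>$, and let $t^e$ be the lowest power occurring in any $x_\la$. By Proposition~\ref{prop:planch}, the series $t^{(\beta,\beta)/2}(x,x)$ starts in degree $2e$. Its first coefficient is the squared norm of the lowest-order term of $x$.

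Apply this to $b\in\BB_>$. By Theorem~\ref{thm:lus}, we have $e=0$, and the values of the elements $b$ at $t=0$ are orthonormal. By Lemma~\ref{lem:int}, these values are integer combinations of labels. Hence $\pm\pi(b)$ is canonical, and distinct $b$ have distinct labels.

Let $T$ be the automorphism $E_{i,k}\mapsto E_{i,k+1}$ of $U^>$. It multiplies $x_\la$ by $w^\la$, so it acts on labels and preserves canonical elements. Since $U^>=\bigcup_mT^{-m}\ff_>$, an element of $U^>$ is determined by its coefficients. This gives the uniqueness of $b_g^+$.

\textbf{Step 2: every label occurs.} Call $g$ \emph{good} if $b_g^+$ exists and lies in $\BB_>$. Let $x$ be a product of elements of $\BB_>$, so that $x\in\NN[t^{\pm1/2}]\BB_>$. By Step 1 and Lemma~\ref{lem:unique}, a label $(\la,\chi)$ is good in either of two situations:
\begin{itemize}[nosep]
\item it occurs with positive coefficient in the lowest-order term of $x$;
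\item $\la$ is a maximal weight of $x$, and $\chi$ occurs in $x_\la$ with a nonzero coefficient in $\NN[t^{\pm1/2}]$.
\end{itemize}
We show that for every positive label $g=(\la,\chi)$, the label $T^mg$ is good for all large $m$. In each case below, we first apply a large power of $T$ to all the elements involved.

Suppose that $\la=(1^n)$ has a single color $i$, and that $\chi$ has highest weight $(\nu_n\geq\dots\geq\nu_1)$. Put $k_s=\nu_s+2s-n-1$ and $x=E_{i,k_1}\cdots E_{i,k_n}$. The Weyl character formula gives $x_\la=t^{n(n-1)/2}(\chi+O(t))$. Since the $k_s$ increase strictly, only $\sigma=1$ contributes to \eqref{eq:pair}, and $(x,x)=(v-v^{-1})^n$. By Step 1, the lowest order of $x$ is then $n(n-1)/2$, so the label is good.

Suppose next that all parts of $\la$ equal $1$. Multiply elements from the previous case, one of each color, with characters $\chi_i$. The product has the single coefficient $\prod_i\chi_i\prod\gamma_{ab}(tw_a/w_b)$, where the second product is over the pairs $a\sim b$ with the color of $a$ coming first. Its lowest-order term is $\prod_i\chi_i$ times fixed powers of determinants. Every $\chi$ arises in this way.

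In general, write $\la=\omega+\la'$, where $\omega$ is the indicator function of the active variables, and use induction on $|\bn|$. We have $c(\omega,\la')=1$. So $b^+_{(\omega,f)}b^+_{(\la',\chi')}$ has maximal weight $\la$, with coefficient $f(t^{-\la'}w)\chi'(tw)$. This is a positive combination of characters. To make $\chi$ occur, let the highest weight of $f$ be a large constant $M$ on the variables with $\la_a\geq2$, and let it agree with that of $\chi$ on the others. Then let $\chi'$ be the remaining part of $\chi$ divided by the $M$-th powers of the determinants. Here $M$ is chosen in each color so that $f$ satisfies \eqref{eq:parity}.

\textbf{Step 3: signs and positivity.} Put $b_g^+=T^{-m}b^+_{T^mg}$ for large $m$. By Step 1, these elements form a basis of $U^>$, and each $b\in\BB_>$ equals $\pm b_g^+$ for some $g=(\la,\chi)$. For large $m$, the product $b\cdot b^+_{T^{2m}g}$ has maximal weight $2\la$. Its coefficient there is the same sign times a positive combination of good labels. So the sign is $+$.

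Finally, a large power of $T$ moves any two elements $b_g^+$ into $\BB_>$. Positivity therefore follows from Theorem~\ref{thm:lus}.
\end{proof}

\begin{cor}\label{cor:unframed}
If $\bL=0$, then every label is the label of a canonical element of $\cC_{\bN,0}$. Products of canonical elements are $\NN[t^{\pm1/2}]$-combinations of canonical elements.
\end{cor}
\begin{proof}
The element $\pi(b_g^+)$ is canonical if the multipartition in $g$ has at most $N_i$ parts of each color $i$. Otherwise it is zero, by Lemma~\ref{lem:unique}. So positivity holds for these labels.

Let $\mathbf 1=(1,\dots,1)$. Since $\bL=0$, we have $c(\mathbf 1,\la)=c(\la,\mathbf 1)=1$ for all $\la$, and $X^{\pm\mathbf 1}\in\cC$. The elements $\pi(b_g^+)$ are homogeneous in $w$ and in $\bn$. So left or right multiplication by a monomial in $X^{\pm\mathbf 1}$ and the $S_i^{\pm1}$ sends them to canonical elements, up to powers of $t^{1/2}$. Every label is obtained in this way from a positive label without passive variables.
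\end{proof}

\section{The canonical basis}\label{sec:basis}

The assignment $E_{i,k}\mapsto F_{i,\mu_i/2-k}$ defines a homomorphism $U^>\to\UU_\mu$. Let $b_g^-$ be the image of $b_g^+$. Its coefficient at $-\la$ is obtained from $(b_g^+)_\la$ by inverting the variables and multiplying by $\prod_aw_a^{\mu_{i(a)}\la_a/2}$, where $i(a)$ is the color of $a$. In particular, $\pi(b_g^-)$ is canonical for large $\bN$.

\begin{dfn}
A \emph{stable label} is a triple $g=(g^+,s,g^-)$, where $g^\pm=(\la^\pm,\chi^\pm)$ are positive labels and $s$ belongs to the Schur basis of $\cG$.

For large $\bN$, it determines a label $(\la_g,\chi_g)$. The weight is $\la_g=\la^+-\la^-$, with the two multipartitions placed on disjoint variables. The character $\chi_g$ is the product of $s$ with the leading coefficients of $b^+_{g^+}$ and $b^-_{g^-}$. In $s$, the $S_i$ are evaluated at all gauge variables, and the rational Schur functions at the passive ones.
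\end{dfn}

The dominance order on the weights $\la_g$ is independent of $\bN$ for large $\bN$, and each of them has finitely many predecessors. From now on $\mu$ is fixed, and ``for large $\bN$'' means for all solutions of \eqref{eq:mu} in which every $N_i$ is large. There are such solutions with every $L_i$ large too: take $L_i=\mu_i+2M$ with $M$ large.

We call $x\in\UU_\mu$ \emph{integral} if $\pi(x)$ is integral for large $\bN$. The integral elements form a bar-stable subring. Proposition~\ref{prop:stab} below defines the stable expansion $[x]$.

\begin{thm}\label{thm:basis}
For each stable label $g$ there is a unique integral, bar-invariant $b_g\in\UU_\mu$ with $[b_g]=g+O(t^{1/2})$. For large $\bN$, the element $\pi(b_g)$ is canonical with label $g$. The $b_g$ form a basis of $\UU_\mu$ over $\Bbbk\otimes\cR$, and a basis of its integral elements over $\bA\otimes\cR$.
\end{thm}

By uniqueness, this basis contains every $b^\pm_g$ and the Schur basis of $\cG$. The proof takes up the rest of the section.

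\subsection{Stabilization}

\begin{prop}\label{prop:stab}
For $x\in\UU_\mu$ there is a unique Laurent series $[x]$ in $t^{1/2}$, whose coefficients are finite $\QQ\otimes\cR$-combinations of stable labels, with the following property. For every $e$, the expansion of $\pi(x)$ agrees with $[x]$ up to order $t^e$ for large $\bN$.
\end{prop}
\begin{proof}
Uniqueness follows by taking $\bL$ large as well. By the defining relations, we may assume that $x=x^+fx^-$, where $x^+$ is a word in the $E$'s, $x^-$ is a word in the $F$'s, and $f\in\cG$. Only finitely many stable weights occur in $\pi(x)$, so we fix one of them, say $\la$. Then
\begin{equation}\label{eq:sum}
\pi(x)_\la=\sum_{\substack{\kappa,\kappa'\geq0\\ \kappa-\kappa'=\la}}x^+_\kappa(t^{\kappa'}w)\,f(t^{\kappa+\kappa'}w)\,x^-_{-\kappa'}(t^\kappa w)\,c(\kappa,-\kappa').
\end{equation}

\textbf{Step 1: the shape of a summand.} Call a gauge variable \emph{idle} if $\kappa_a=\kappa'_a=0$. The other gauge variables are the active variables of $\la$ and a set $Y$ of passive variables, whose size is bounded independently of $\bN$. The idle and flavor variables enter a summand only through $f$ and through the factor
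\[\prod_{a\text{ not idle}}\ \prod_{j=0}^{\min(\kappa_a,\kappa'_a)-1}\psi_a^\circ(t^{|\la_a|+1+2j}w_a),\qquad \psi^\circ_a(u)=\prod_{b\text{ idle or flavor}}\gamma_{ab}(u/w_b).\]
The function $\psi_a^\circ$ is given by the lower sign in \eqref{eq:psi}, with $\cG$ evaluated at the idle variables. In that formula $\mu$ is increased by one simple root for each variable that is not idle. In particular, the power of $u$ in front does not depend on $\bN$.

Now substitute $u=t^kw_a$ with $k\geq1$. Each factor of \eqref{eq:psi} becomes a series in $t$ whose coefficients are universal symmetric functions, with one exception. For $k=1$, one denominator becomes $\prod_b(1-w_a/w_b)$, the product over the idle $b\approx a$. This happens exactly once for each $a\in Y$, and never for active $a$.

It follows that the coefficient of $t^e$ in \eqref{eq:sum} is a finite sum, independent of $(\bN,\bL)$, of expressions
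\begin{equation}\label{eq:term}
z\,\prod_iS_i^{m_i}\,\sum_Y\frac{G(w_{\rm active},w_Y)\,s(w_{\rm idle})}{\prod_{a\in Y}\prod_{b\text{ idle},\,b\approx a}(1-w_a/w_b)} .
\end{equation}
Here $z\in\QQ\otimes\cR$, and $s$ is a product of rational Schur functions. The sum is over ordered tuples $Y$ of distinct passive variables with prescribed colors. The function $G$ is a Laurent polynomial divided by factors $1-w_a/w_b$. By \eqref{eq:parity}, the variables of $Y$ occur in it with integer exponents.

For $a,b\in Y$, the pole of $G$ along $w_a=w_b$ is at most simple. Indeed, $\kappa_a-\kappa_b=\kappa'_a-\kappa'_b$, so by Lemma~\ref{lem:poles}(a) the factors $x^\pm$ in \eqref{eq:sum} have no pole there. The factor $c(\kappa,-\kappa')$ has at most a simple one.

\textbf{Step 2: the active variables.} The sum of the expressions \eqref{eq:term} is a Laurent polynomial. Its degrees in each active variable are bounded above and below independently of $\bN$, because the orders of each $G$ at $0$ and $\infty$ are. Expand each $G$ in a region where the active variables are successively much smaller than all the others. Only finitely many monomials in the active variables matter, independently of $\bN$. The coefficient of each is a Laurent polynomial in $w_Y$ divided by the Weyl denominator of $Y$.

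\textbf{Step 3: the passive variables.} We are left, in each color, with sums
\[\sum_{Y=(a_1,\dots,a_k)}\frac{w_{a_1}^{\tau_1}\cdots w_{a_k}^{\tau_k}\ s_{\nu,\nu'}(w_{\rm idle})}{\prod_{p<q}(1-w_{a_q}/w_{a_p})\ \prod_p\prod_{b\text{ idle}}(1-w_{a_p}/w_b)}.\]
This is Weyl's formula, in the passive variables, for the possibly non-dominant weight
\[(\nu_1,\nu_2,\dots,0,\dots,0,\dots,-\nu'_2,-\nu'_1,\tau_1,\dots,\tau_k).\]
Straightening this weight involves only a bounded number of its last entries. So for large $\bN$ the sum is either $0$ or $\pm s_{\nu,\nu''}$, with the sign and $\nu''$ independent of $\bN$.

The resulting Laurent polynomial is symmetric within the blocks of $\la$ and satisfies \eqref{eq:parity}. It is therefore a combination of stable labels of weight $\la$.
\end{proof}

\subsection{Triangularity and the proof of Theorem~\ref{thm:basis}}

\begin{lem}\label{lem:M}
There are integral elements $M_g\in\UU_\mu$, indexed by the stable labels, such that for large $\bN$ we have $\pi(M_g)_{\la_g}=\chi_g$ and all other dominant weights of $\pi(M_g)$ are lower. They form a basis of $\UU_\mu$ over $\Bbbk\otimes\cR$, and of its integral elements over $\bA\otimes\cR$.
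\end{lem}
\begin{proof}
By the defining relations and Theorem~\ref{thm:half}, the integral elements $b^+_{g^+}\,s\,b^-_{g^-}$ span $\UU_\mu$. Such a product has the unique maximal dominant weight $\la_g$, and $c(\la^+,-\la^-)=1$. Its coefficient at $\la_g$ is the product of the two leading coefficients with $s(t^{\la^++\la^-}w)$.

Up to a power of $t^{1/2}$, this coefficient is $\chi_g$ plus an $\bA$-combination of labels of the same weight whose rational Schur functions have smaller size $|\nu|+|\nu'|$. Induction on this size gives combinations $M_g$ with the stated leading terms, and these still span $\UU_\mu$.

For large $\bN$ and $\bL$, finitely many stable labels multiplied by finitely many Schur basis elements of $\cR$ give distinct characters. Looking at a maximal weight shows that the $M_g$ are linearly independent. If $\sum_g c_gM_g$ is integral, it also shows that $c_g\in\bA\otimes\cR$ for the $g$ of maximal weight. We subtract these terms and use induction.
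\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
We use induction on $\la_g$. By the inductive hypothesis, the $b_{g'}$ of lower weight and the $M_{g'}$ of lower weight have the same span over $\bA\otimes\cR$.

The element $\overline{M_g}-M_g$ is integral and has only lower weights. So it equals $\sum c_{g'}b_{g'}$, where $c_{g'}\in\bA\otimes\cR$ and $\overline{c_{g'}}=-c_{g'}$. Write $c_{g'}=d_{g'}-\overline{d_{g'}}$ with $d_{g'}\in\bA\otimes\cR$. Then $M=M_g+\sum d_{g'}b_{g'}$ is integral and bar-invariant.

Suppose that $[M]-g$ starts in degree $-e\leq0$. Its first coefficient is a finite sum $\sum z_{g'}g'$ over labels of lower weight, and $z_{g'}\in\cR$ by integrality. Subtract $(t^{-e}+t^e)\sum z_{g'}b_{g'}$ from $M$ if $e>0$, and subtract $\sum z_{g'}b_{g'}$ if $e=0$. This keeps $M$ integral and bar-invariant, and it raises the starting degree. After finitely many steps we obtain $b_g$.

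By Proposition~\ref{prop:stab}, the element $\pi(b_g)$ is canonical for large $\bN$. Uniqueness follows from Lemmas~\ref{lem:unique} and~\ref{lem:M}. The $b_g$ are unitriangular with respect to the $M_g$, which proves the statements about bases.
\end{proof}

\section{Positivity}\label{sec:pos}

Call a nonempty set $J\subset I$ \emph{admissible for $\mu$} if two conditions hold. First, attaching a new leaf to each vertex of $J$ gives the Dynkin diagram of a simply-laced simple Lie algebra $\Gg'$. Second, $\mu$ is congruent modulo the root lattice of $\Gg$ to an integral combination of the $\varpi_j$ with $j\in J$.

\begin{thm}\label{thm:pos}
Let $J$ be admissible for $\mu$. The elements $z\,b_g$, where $z$ runs over the Schur basis of $\cR_J$ and $g$ over the stable labels, form a $\Bbbk$-basis of $\UU_{\mu,J}$ with structure constants in $\NN[v^{\pm1/2}]$.
\end{thm}
\begin{proof}
They form a basis by Theorem~\ref{thm:basis}. The Schur basis of $\cR_J$ has nonnegative structure constants, so it suffices to consider a product
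\[b_gb_{g'}=\sum c_{z,g''}\,z\,b_{g''}\qquad(c_{z,g''}\in\bA).\]
By admissibility, \eqref{eq:mu} has solutions with $\bL$ supported on $J$ and with all $L_j$, $j\in J$, arbitrarily large. Each $\varpi_j$ has positive coordinates in the basis of simple roots, so all $N_i$ are then large too. For such a solution, $\pi$ factors through $\UU_{\mu,J}$. It sends $b_g$, $b_{g'}$ and the finitely many $z\,b_{g''}$ to canonical elements, and the last of these have distinct labels.

Now regard the flavor variables attached to $j$ as gauge variables whose color is the new leaf at $j$. Let $\cC'$ be the resulting unframed algebra for $\Gg'$. For weights that vanish on the new colors, the functions $h$, $c$ and $\phi$ are unchanged, and so are $W$ and $\cO$. Hence $\cC_{\bN,\bL}$ is a subalgebra of $\cC'$, and its canonical elements remain canonical in $\cC'$.

Canonical elements with distinct labels are linearly independent. Corollary~\ref{cor:unframed}, applied to $\Gg'$, therefore gives $c_{z,g''}\in\NN[v^{\pm1/2}]$.
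\end{proof}

The following choices of a single vertex $J$ give the cases listed in the abstract.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$\Gg$ & $J$ & $\Gg'$ & shifts covered\\ \hline\hline
$A_n$ & an end vertex & $A_{n+1}$ & all\\ \hline
$D_n$ & the vector vertex & $D_{n+1}$ & the root lattice and the vector class\\ \hline
$D_4,D_5,D_6,D_7$ & either spinor vertex & $D_5,E_6,E_7,E_8$ & the class of that vertex\\ \hline
$E_6,E_7$ & a minuscule vertex & $E_7,E_8$ & all\\ \hline
\end{tabular}
\end{center}

\begin{ex}
Put $m=k+l$, and write $(v-v^{-1})\psi^\pm_{i,m}=\theta^\pm-\overline{\theta^\pm}$, where $\theta^\pm$ involves only positive powers of $v$. By \eqref{r4}, the element
\[b=E_{i,k}F_{i,l}-\theta^--\overline{\theta^+}\]
is bar-invariant.

The weight zero coefficient of $\pi(E_{i,k}F_{i,l})$ is $(t-t^{-1})\big(\oint_{|u|=1}u^m\psi_i(u)-\psi^-_{i,m}\big)$, and the integral is $O(t^{N_i})$. So the weight zero part of $[b]$ is $-\overline{\theta^-}-\overline{\theta^+}$, which is $O(t)$. Hence $b$ belongs to the canonical basis.

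For $\Gg=\mathfrak{sl}_2$ and total shift $2$, which is the shift studied in \cite{GS}, this gives
\[E_0F_0=b+K^{-1}\big(v^2e_1^-+v\,\zeta^-\big)+K\big(v^{-2}e_1^++v^{-1}\zeta^+\big).\]
Here $e_1^\pm\in\cG$, and $\zeta^\pm$ are the corresponding central elements of $\cR$. Each of the five terms is a power of $v$ times an element of the basis in Theorem~\ref{thm:pos}.
\end{ex}

\end{document}
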